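# The size of the giant component for every degree sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a uniformly random simple graph with a given degree sequence, and keep each edge independently with probability $p=p(n)$. We determine the order of the largest component up to $o(n)$, and show that all other components have order $o(n)$. No bound on the maximum or average degree is assumed, and $p$ is arbitrary. We exclude only two degenerate families, in which the answer can be random. We also count the graphs with any given degree sequence and $m$ edges up to a factor $e^{o(m)}$, and prove a conjecture of Mehrdad.

## 1. Introduction

Let $d=(d_1,\dots,d_n)$ be a graphic sequence with all $d_i\ge1$, and put $m=\frac12\sum d_i$. Let $G$ be uniform among the $\mathcal N(d)$ simple graphs with these degrees. Let $G_p$ keep each edge independently with probability $p$; kept edges are *open*. Both $d$ and $p$ depend on $n\to\infty$. Write $L_1,L_2$ for the orders of the two largest components, and $N_{\ge k}$ for the number of vertices in components of order at least $k$. An event holds *wvhp* if its probability is $1-e^{-\Omega(n)}$.

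### Previous results

Molloy and Reed [MR] found the size of the giant component under regularity conditions, later weakened by Janson and Luczak [JL]. Bollobás and Riordan [BR] found it, with exponential error bounds, for fixed $p$ whenever the degree distribution converges together with its finite mean and the limit gives positive mass to degrees at least 3. Beyond this uniformly integrable case, the configuration model can give the wrong answer.

Joos, Perarnau, Rautenbach and Reed [JPRR] decided, for arbitrary $d$ and $p=1$, *whether* there is a giant. They asked for its precise size, and for the behaviour under percolation. Addario-Berry, Reed and Yap [ARY] study the structure of this giant, including its diameter and mixing time.

For percolation with $m=O(n)$, Fountoulakis, Joos and Perarnau [FJP] gave criteria for a positive threshold. For $m/n\to\infty$, Lichev, Mitsche and Perarnau [LMP] gave bounds on $L_1$ and criteria for jumps, describing themselves as "far from being able to classify all such degree sequences". Some sequences with growing degrees can be treated by combining cut-metric limit theorems [CDS, M] with [BBCR, BJR].

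Here we determine the size in general.

### Two concave programs

Let $\mathcal P$ be the polytope of symmetric matrices $q\in[0,1]^{n\times n}$ with zero diagonal and row sums $d$. Write $q_i$ for the $i$th row, and $h(x)=-x\log x-(1-x)\log(1-x)$.

For $x\in[0,1]^n$ with integer sum $r$, let $\mu_x$ be the maximum-entropy law on $r$-subsets of $[n]$ with inclusion probabilities $x_j$. Let $S(x)$ be its entropy. Define
$$H(q)=\sum_{i<j}h(q_{ij}),\qquad B(q)=\sum_iS(q_i)-H(q).$$
The maximizer $w$ of $H$ on $\mathcal P$ is the maximum-entropy matrix of [BH, CDS].

The function $B$ is the *Bethe entropy*. It is concave (Lemma 4). It therefore has a maximizer $q^*$ that is *invariant*, meaning unchanged by degree-preserving permutations of $[n]$. Fix any such $q^*$.

### Results

Put $M=\sum_{i:\,d_i\ne2}d_i$ and $n_+=|\{i:d_i\ge2\}|$. Every sequence of pairs $(d,p)$ has a subsequence in one of the following four regimes. In each we define a number $\rho$, with the convention $0^0=1$.

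**I. $pm/n\to\infty$.** Put $\rho=\frac1n\sum_i\bigl(1-(1-p)^{d_i}\bigr)$.

**II. $pm=O(n)$ and $p\to0$.** Put $\rho=\frac1n\sum_i\rho_i$, where $(\rho_i)$ is the largest solution in $[0,1]^n$ of
$$\rho_i=1-\exp\Bigl(-p\sum_jw_{ij}\rho_j\Bigr).$$

**III. $m=O(n)$, $p\to p_0>0$ and $M+(1-p)n=\Omega(n)$.** We also require, as we may on a subsequence, that all the limits
$$a^K(k,j)=\lim_{n\to\infty}\frac1n\sum_{i:\,d_i=k}\mu_{q_i^*}\bigl(\text{exactly $j$ members have degree}\le K\bigr)$$
exist. By stochastic monotonicity in $K$, these converge as $K\to\infty$ to the law of a pair $(D,J)$. Put
$$\rho=1-\mathbb E\bigl[(1-p_0)^{D-J}y^J\bigr],$$
where $y$ is the smallest solution in $[0,1]$ of
$$y=1-p_0+p_0\,\frac{\mathbb E\bigl[J(1-p_0)^{D-J}y^{J-1}\bigr]}{\mathbb EJ}.\tag{1}$$
If $\mathbb EJ=0$, the value of $y$ is irrelevant.

**IV. $M+(1-p)n=o(n)$.** Put $\rho=1-\xi^2$, where $\xi$ is the smallest solution in $[0,1]$ of $2m\xi=\sum_id_i(1-p+p\xi)^{d_i-1}$.

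**Theorem 1.** *Assume that*
$$M+(1-p)n\to\infty\qquad\text{and}\qquad \frac{p(1-p)}{1+n_+}\to0.\tag{2}$$
*Then, in each regime, $L_1(G_p)/n-\rho\to0$ and $L_2(G_p)/n\to0$ in probability.*

*In regimes I–III, if $p\to0$ or $n_+=\Omega(n)$, then for every $\varepsilon>0$ both quantities are wvhp at most $\varepsilon$ in absolute value.*

Condition (2) only excludes certain cases in which all but boundedly many degrees are 2, or all but boundedly many are 1. Neither part can be dropped:

- If $p=1$ and $M=O(1)$, then $L_1/n$ is not concentrated [JPRR].
- The same is true for $d=(n/4,n/4,1,\dots,1)$ and $p=1/2$ [FJP].

For $p=1$, condition (2) is exactly the hypothesis $M\to\infty$ of [JPRR], so Theorem 1 answers their question about the size. For uniformly integrable degrees we have $J=D$, and we recover the formula of [BR]. The theorem is a first-order result and does not describe the critical window.

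Without vertices of linear degree, regime III differs from the classical formula by a single parameter.

**Corollary 2.** *In regime III, suppose that $\Delta:=\max d_i=o(n)$, and let*
$$\alpha=\lim_{K\to\infty}\lim_{n\to\infty}\frac{\sum_{i,j:\,d_i,d_j\le K}w_{ij}}{\sum_{i:\,d_i\le K}d_i}.$$
*Then $\rho=1-\mathbb E\xi^D$, where $\xi$ is the smallest solution in $[0,1]$ of*
$$\xi=1-p_0+\alpha p_0\,\mathbb E[D\xi^{D-1}]/\mathbb ED.$$

For example, take $p=1$, with $\sqrt n$ vertices of degree $\sqrt n$ and all others of degree 1. Computing $w$ gives $\rho^3=(1-\rho)^2$, so $\rho=0.5698\ldots$. The configuration model gives $1/2$.

The proof rests on an enumeration theorem. Let $\vec{\mathcal N}(d)$ count the loopless digraphs with in- and out-degree sequence $d$, where opposite arcs are allowed.

**Theorem 3.** *Uniformly over graphic sequences with positive entries:*

1. *$\vec{\mathcal N}(d)\le\mathcal N(d)^2\prod_i(1+d_i)^2$, and $\log\mathcal N(d)\ge H(w)-O\bigl(n\log(2+m/n)\bigr)$.*
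2. *$\log\mathcal N(d)=B(q^*)+o(m)$.*

Part 1 proves Conjecture 1.1 of Mehrdad [M], who obtained it with an extra factor $\log n$ in the exponent. We use his closed-trail correspondence and his switching of odd components. The division into counting small components and then sprinkling follows [BR] and goes back to Erdős and Rényi.

Convergence in probability and "wvhp" both hold as soon as every subsequence has a further subsequence along which they hold. We pass to subsequences freely.

## 2. Counting graphs

Write $\mathrm{Ent}$ for Shannon entropy, $\Gamma(v)$ for the neighbourhood of $v$, and $e_r$ for the elementary symmetric polynomial of degree $r$. The function $S$ is continuous, and entropy duality gives
$$S(x)=\inf_{\lambda>0}\Bigl[\log e_r(\lambda)-\sum_jx_j\log\lambda_j\Bigr].\tag{3}$$

**Lemma 4.** *Fix an integer $1\le r<n$, and consider $x\in[0,1]^n$ with sum $r$.*

*(a) $0\le\sum_jh(x_j)-S(x)\le\log(4r)$.*

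*(b) The function $S(x)+\sum_jx_j\log x_j$ is concave. Moreover, $B$ is concave.*

*Proof.* (a) The first inequality is subadditivity. For the second, scale $\lambda$ in (3) so that independent Bernoulli variables with means $\lambda_j/(1+\lambda_j)$ have expected sum $r$. Then $r$ is a mode of the sum [D]. The sum is less than $2r$ with probability at least $1/2$, so $e_r(\lambda)\ge\prod_j(1+\lambda_j)/(4r)$. Now use $\log(1+\lambda_j)-x_j\log\lambda_j\ge h(x_j)$.

(b) As in [AO], substitute $\lambda_j=x_jy_j$ in (3), for $x>0$. Since $\log e_r$ is concave on the positive orthant, our function is an infimum of concave functions. Continuity covers the boundary. Taking complements shows that $S(x)+\sum(1-x_j)\log(1-x_j)$ is concave too. The average of the two is $S(x)-\frac12\sum h(x_j)$, and summing this over the rows of $q$ gives $B$. ∎

### 2.1 The lower bounds in Theorem 3

Anari and Oveis Gharan [AO, Theorem 1.1] proved the following. If $P,Q$ are real stable multilinear polynomials with nonnegative coefficients $P_A,Q_A$, and $x$ has entries in $[0,1]$, then
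$$\sum_AP_AQ_A\ge e^{-\sum h(x_j)}\inf_{y>0}\frac{P(y)}{y^x}\inf_{z>0}\frac{Q(z)}{z^x}.$$
Take $P=\prod_ie_{d_i}(y_{ij}:j\ne i)$, $Q=\prod_je_{d_j}(z_{ij}:i\ne j)$ and $x=q^*$. By (3) and Lemma 4(a),
$$\tfrac12\log\vec{\mathcal N}(d)\ge B(q^*)\ge H(w)-\sum_i\log(4d_i).\tag{4}$$

Take a digraph counted by $\vec{\mathcal N}(d)$. Let $I$ be the graph of pairs joined in both directions, and let $U$ consist of the remaining arcs. In $U$, each vertex $v$ has equal in- and out-degree $k_v$. We ignore isolated vertices of $U$.

A *transition system* chooses at each vertex a bijection from its in-arcs to its out-arcs in $U$. It decomposes $U$ into closed trails, called *circuits*. A *state* is a digraph with a transition system, and has weight $1/\prod k_v!$. The total weight is $\vec{\mathcal N}(d)$. A state is *Eulerian* if each component of $U$ is one circuit. Steps 1 and 2 follow [M].

**Step 1. States whose circuits are all even have total weight $\mathcal N(d)^2$.**

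An even circuit has two orientations and two alternating red–blue colourings. Exchange orientations for colourings. This produces two graphs with degrees $d$ and intersection $I$, together with a pairing of red and blue edges at each vertex. Each ordered pair of graphs has exactly $\prod k_v!$ such pairings.

**Step 2. Removing odd components.**

In an Eulerian state the number of odd circuits is even, since $U$ has $2m-2|I|$ arcs. Pair them up by a fixed rule.

Consider one pair of odd circuits $(u_t),(v_t)$. The sequence $\{u_t,v_{-t}\}$ has an odd period, so two consecutive terms are both in $I$ or both outside $I$. Hence there are arcs $u\to a$ and $b\to v$, one on each circuit, such that $uv,ab$ are both in $I$ or both outside $I$.

Replace these arcs by $u\to v$ and $b\to a$, with the inherited transitions. If $uv,ab\in I$, also replace them in $I$ by $ua,bv$. This merges the two circuits and preserves degrees and weight.

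Doing this for every pair gives a state whose circuits are all even. The original state can be recovered from the set of new arcs, because each merged component contains exactly two of them. This set has at most one arc leaving each vertex, and its size is at most the original number of components of $U$.

**Step 3. Making a state Eulerian.**

Fix the digraph and choose the transitions uniformly. For $A\subseteq V(U)$, let $\mathcal E_A$ be the event that joining circuits which share a vertex of $A$ connects each component of $U$. This event does not depend on the transitions at vertices of $A$.

Given the transitions away from $v$, the circuits through $v$ are the cycles of a uniform permutation of $k_v$ objects. With probability $1/k_v$ there is just one. Hence $\mathbb P(\mathcal E_{A\setminus v})\ge\mathbb P(\mathcal E_A)/k_v$ for $v\in A$, and so
$$\mathbb P(\mathcal E_A)\le\mathbb P(\text{Eulerian})\prod_{v\in A}k_v.\tag{5}$$
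Taking $A=V(U)$ and using Steps 1 and 2 gives $\vec{\mathcal N}(d)\le\mathcal N(d)^2\prod d_i(1+d_i)$. With (4) and Jensen's inequality, this proves part 1.

**Step 4. A random state has $o(m)$ circuits in expectation.**

Choose a state according to weight, and fix $K$. The expected number of circuits through $v$ is at most $1+\log d_v$. So circuits that are longer than $K$, or meet a vertex of degree above $K$, number $O(m\log K/K)$ in expectation.

Every other circuit contains a directed cycle of length at most $K$ on vertices of degree at most $K$. Condition on the arcs meeting higher-degree vertices. What remains is a uniform loopless digraph with prescribed degrees at most $K$ and, say, $m'$ arcs. The usual two-arc switching shows that any $j\le K$ specified arcs are present with probability $O_K(m'^{-j})$. There are at most $2m'$ non-isolated vertices, so the expected number of these cycles is $O_K(1)$. Let $K\to\infty$.

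Now choose $s=o(m)$ so that states with at most $s$ circuits carry at least half the weight. Put $b=\sum_{j\le s}\binom{2m}j=e^{o(m)}$. Each such state satisfies $\mathcal E_A$ for some $|A|\le s$, and its $U$ has at most $s$ components. Summing (5) over these $A$ costs a factor at most $b$, and so does Step 2. Thus $\vec{\mathcal N}(d)\le2b^2\mathcal N(d)^2$. By (4),
$$\log\mathcal N(d)\ge B(q^*)-o(m).\tag{6}$$

### 2.2 The upper bound, and typical neighbourhoods

Fix a large $T$. Let $V_a=\{i:d_i=a\}$ and $n_a=|V_a|$. Let $L$ be the union of the classes $V_a$ with $a\le T$ and $n_a\ge\sqrt n$. For invariant $q$, put
$$\Phi(q)=\sum_{i\in L}S(q_i)+\sum_{\{i,j\}\subseteq L^c}h(q_{ij})+\sum_{\{i,j\}\subseteq L}(q_{ij}\log q_{ij}-q_{ij}).$$
Invariance gives $q_{ij}=O_T(n^{-1/2})$ on $L\times L$. Lemma 4(a), applied to the rows outside $L$, therefore gives
$$|\Phi(q)-B(q)|\le\epsilon_Tm+o(n),\qquad\epsilon_T=2\log(4T)/T.\tag{7}$$

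Let $\mathcal F$ be a nonempty invariant family of graphs with degrees $d$. Suppose that, for all classes in $L$, the number $m_{ab}$ of adjacent pairs in $V_a\times V_b$ is constant on $\mathcal F$. For a uniform member of $\mathcal F$, let $q$ be the matrix of edge probabilities and $\nu_i$ the law of $\Gamma(i)$. We claim that
$$\log|\mathcal F|\le\Phi(q)-\Lambda+o(n),\qquad\Lambda:=\sum_{i\in L}\bigl(S(q_i)-\mathrm{Ent}(\nu_i)\bigr)\ge0.\tag{8}$$

For $i\in L$ and $V_b\subseteq L$, let $\tau_{ib}=|\Gamma(i)\cap V_b|$, and put $\sigma_i=(\Gamma(i)\setminus L,(\tau_{ib})_b)$. By invariance, given $\sigma_i$, the set $\Gamma(i)\cap L$ is uniform subject to these counts. Therefore
$$\sum_{i\in L}\mathrm{Ent}(\nu_i)=\sum_{i\in L}\mathrm{Ent}(\sigma_i)+\sum_{a,b}m_{ab}\log n_b-\mathbb E\sum_{i,b}\log\tau_{ib}!+o(n).$$
Counting pairings of half-edges, the number of graphs on $L$ with given $(\tau_{ib})$ is at most
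$$\prod_{a<b}m_{ab}!\prod_a(m_{aa}-1)!!\Big/\prod_{i,b}\tau_{ib}!.$$
A graph is determined by its restrictions to $L^c$ and $L$, together with the $\sigma_i$. Subadditivity and Stirling's formula now give
$$\log|\mathcal F|\le\sum_{\{i,j\}\subseteq L^c}h(q_{ij})+\sum_{i\in L}\mathrm{Ent}(\nu_i)+\frac12\sum_{a,b}m_{ab}\Bigl(\log\frac{m_{ab}}{n_an_b}-1\Bigr)+o(n).$$
The last sum, with its factor $\frac12$, equals the last sum in $\Phi(q)$ up to $o(n)$. This proves (8).

There are polynomially many possibilities for $(m_{ab})$. Apply (7) and (8) to the largest family and let $T\to\infty$. Together with (6), this completes the proof of Theorem 3. ∎

**Proposition 5.** *In regime III, fix $K,k,j$ and $\varepsilon>0$. Then wvhp the number of vertices of degree $k$ with exactly $j$ neighbours of degree at most $K$ is within $\varepsilon n$ of $a^K(k,j)n$.*

*Proof.* Take $T\ge k$ large and $\delta$ small. Partition the graphs according to $(m_{ab})$ and the number in question. Families with fewer than $e^{-\delta n}\mathcal N(d)$ members have total probability $e^{-\Omega(n)}$. For any other family, (6) and (8) give
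$$\Phi(q)\ge B(q^*)+\Lambda-\delta n-o(n).$$

The function $\Phi-\frac12\sum_{i\in L}S(q_i)$ is concave by Lemma 4(b). Indeed, up to a linear term it equals
$$\frac12\sum_{i\in L}\Bigl[S(q_i)+\sum_jq_{ij}\log q_{ij}\Bigr]-\frac12\sum_{i\in L,\,j\notin L}q_{ij}\log q_{ij}+\sum_{\{i,j\}\subseteq L^c}h(q_{ij}).$$
Put $\bar q=(q+q^*)/2$ and $\mu_i=\mu_{q_i^*}$. Pinsker's inequality gives
$$S(\bar q_i)\ge\mathrm{Ent}\bigl(\tfrac{\mu_i+\nu_i}2\bigr)\ge\tfrac12\bigl(S(q_i^*)+\mathrm{Ent}(\nu_i)\bigr)+\tfrac18\|\mu_i-\nu_i\|_1^2.$$
Hence
$$\Phi(\bar q)\ge\tfrac12\bigl(\Phi(q)+\Phi(q^*)\bigr)-\tfrac14\Lambda+\tfrac1{16}\sum_{i\in L}\|\mu_i-\nu_i\|_1^2.$$
Since $B(\bar q)\le B(q^*)$, estimate (7) yields
$$\sum_{i\in L}\|\mu_i-\nu_i\|_1^2=O(\epsilon_Tm+\delta n)+o(n).$$
The number in question is constant on the family, so it equals its expectation computed from the $\nu_i$. As $m=O(n)$, Cauchy–Schwarz finishes the proof. ∎

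## 3. Small components

From now on, $p'=(1-\eta)p$.

**Proposition 6.** *In regimes I–III, for every $\varepsilon>0$ there are $\eta\in(0,1)$ and $k_0$ such that, for every fixed $k$, wvhp*
$$N_{\ge k_0}(G_p)\le(\rho+\varepsilon)n\qquad\text{and}\qquad N_{\ge k}(G_{p'})\ge(\rho-\varepsilon)n.$$

We use two facts, both uniform in the underlying graph and edge probabilities. Write $\mathrm{vol}(A)=\sum_{i\in A}d_i$.

**(F1)** *In a random graph with independent edges, $N_{\ge k}$ is wvhp within $\varepsilon n$ of its mean.*

This follows from Talagrand's inequality. One edge changes $N_{\ge k}$ by at most $2k$, and any lower bound on it is certified by a spanning forest.

**(F2)** *For every $\zeta>0$ and all large fixed $K$, wvhp every set $A$ of vertices of degree above $K/p$ with $\mathrm{vol}(A)\ge\zeta n/p$ meets at least $p\,\mathrm{vol}(A)/4$ open edges.*

By Chernoff's bound, a given $A$ fails with probability at most $e^{-p\,\mathrm{vol}(A)/16}\le e^{-\zeta n/32}e^{-K|A|/32}$. Sum over $A$.

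In particular, if $K>4k$ as well, then wvhp
$$\mathrm{vol}\{i:d_i>K/p,\ i\text{ has fewer than $k$ open edges}\}<\zeta n/p.\tag{9}$$

### 3.1 Regime I

Fix $k,\zeta$, and take $K$ as in (9). Call a vertex *low* if its degree is at most $K/p$. Let $P_t$ be the probability that $G$ has exactly $t$ edges between low vertices.

Choose such an edge $uv$, and an oriented edge $ab$ with neither end low, $a\notin\Gamma(u)$ and $b\notin\Gamma(v)$. There are at least $2m-4Kn/p\ge m$ choices for $ab$. Replace $uv,ab$ by $ua,vb$. This can be reversed in at most $(Kn/p)^2$ ways. So, for large $n$ and $t\ge\zeta n/(2p)$,
$$P_t\le\frac{(Kn/p)^2}{tm}P_{t-1}\le\tfrac12P_{t-1}.$$
Thus wvhp at most $\zeta n/p$ edges join low vertices, and at most $2\zeta n$ of them are open.

A component of order in $[2,k)$ contains one of these open edges or a vertex counted in (9). Hence
$$\text{wvhp at most $3k\zeta n$ vertices lie in components of order in }[2,k).\tag{10}$$
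By (F1), $N_{\ge2}(G_p)$ is concentrated at $\rho n$. The same arguments apply to $p'$. Finally, concavity gives $1-(1-p')^{d_i}\ge(1-\eta)(1-(1-p)^{d_i})$. Proposition 6 follows.

### 3.2 Regime II

Let $\kappa=pw$. Consider the branching process with a uniform root type in $[n]$, in which type $i$ has independent $\mathrm{Poisson}(\kappa_{ij})$ numbers of children of each type $j$. Its survival probability is $\rho$. Let $\theta_k$ be the probability that it has at least $k$ individuals.

Let $\mathbb Q$ be the law with independent edge probabilities $w_{ij}$, and $\mathbb Q_p$ its percolation. Under $\mathbb Q_p$, explore a component one pair at a time until $k$ vertices are found, coupling each Bernoulli variable with a Poisson variable. Mismatches have total probability at most $kp$, and repeated types at most $k^2p$. So, by (F1), $N_{\ge k}$ is wvhp close to $\theta_kn$ under $\mathbb Q_p$.

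**Transfer to $G_p$.** Since $h$ has infinite slope at 0 and 1, an entry of $w$ is 0 or 1 only if that entry is constant on $\mathcal P$. First-order optimality then shows that every graph with degrees $d$ has $\mathbb Q$-probability $e^{-H(w)}$ (see [BH, M]).

Let $\mathcal B$ be the set of graphs with degrees $d$ for which $|\mathbb E(N_{\ge k}(G_p)\mid G)-\theta_kn|>\varepsilon n$. Suppose that $|\mathcal B|\ge e^{-n}\mathcal N(d)$. By Theorem 3, the uniform law $\mathbb U$ on $\mathcal B$ has relative entropy
$$\mathrm{KL}(\mathbb U\|\mathbb Q)=O\bigl(n\log(2+m/n)\bigr).$$
Percolation looks only at a $p$-random set of pairs, and $\mathbb Q$ is a product measure. Shearer's inequality and data processing therefore give
$$\mathrm{KL}(\mathbb U_p\|\mathbb Q_p)\le p\,\mathrm{KL}(\mathbb U\|\mathbb Q)=o(n),$$
where we used $m/n=O(1/p)$.

By (F1), however, the event $|N_{\ge k}-\theta_kn|>\varepsilon n/2$ has probability at least $1/2$ under $\mathbb U_p$, and $e^{-\Omega(n)}$ under $\mathbb Q_p$. This forces relative entropy $\Omega(n)$, a contradiction. So $\mathbb P(G\in\mathcal B)<e^{-n}$, and $N_{\ge k}(G_p)$ is wvhp within $2\varepsilon n$ of $\theta_kn$. The corresponding statement holds for $p'$.

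**Uniform continuity.** Let $g$ be the vector of survival probabilities for $\kappa'=(1-\eta)\kappa$. In the $\kappa$-process, mark each individual with probability $1-e^{-\sigma}$. Let $f_i\ge g_i$ be the probability of seeing a mark when starting from type $i$. Then
$$-\log(1-f)=\sigma+\kappa f,\qquad-\log(1-g)=\kappa'g.$$
Put $a=f-g$. Subtracting these equations gives
$$\frac{a_i}{1-g_i}+\frac{a_i^2}2\le\sigma+(\kappa'a)_i+\eta(\kappa f)_i.$$
The $\kappa'$-process conditioned on extinction has mean matrix $(\kappa'_{ij}(1-g_j))$, whose spectral radius is at most 1. Since $\kappa'$ is symmetric, this gives $\langle a,\kappa'a\rangle\le\sum a_i^2/(1-g_i)$. Multiplying the last display by $a_i$ and summing,
$$\frac1n\sum_ia_i^3\le2\sigma+4\eta pm/n.$$
With $\bar g=\frac1n\sum g_i$, it follows that
$$\bar g\le\rho\le\theta_{k_0}\le\bar g+(2\sigma+4\eta pm/n)^{1/3}+e^{-\sigma k_0}.$$
For every $k$, the $\kappa'$-process has at least $k$ individuals with probability at least $\bar g$. Choosing $\sigma,\eta$ small and then $k_0$ large proves Proposition 6.

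### 3.3 Regime III

Consider the following tree. The root has type $(D,J)$ and $J$ children. Every other individual has the law of $(D,J)$ biased by $J$, and has $J-1$ children. An individual of type $(k,j)$ also carries $k-j$ *hub edges*.

Percolate all edges with probability $x$. Let $\rho_s(x)$ be the probability that the root cluster has exactly $s$ individuals and no open hub edge. Put $\rho(x)=1-\sum_s\rho_s(x)$. The usual recursion gives $\rho(p_0)=\rho$.

Fix $s$ and a large $K$, and condition on the edges meeting vertices of degree above $K$. The remaining graph is uniform with bounded degrees, and Proposition 5 gives the joint distribution of original and remaining degrees. Unless its number of edges is negligible, in which case these edges can be ignored, it is a configuration model conditioned on an event of probability bounded below [B].

The exploration and Azuma arguments of [BR, Lemmas 4 and 8, Theorem 17] now apply, with the original degrees as marks. They show that the proportion of vertices in $s$-vertex components containing no vertex of degree above $K$ is wvhp close to the analogue of $\rho_s(p_0)$ for $a^K$. This analogue tends to $\rho_s(p_0)$ as $K\to\infty$, since $\mathbb ED<\infty$. The other $s$-vertex components contain at most $2sm/K$ vertices in total.

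The same holds for $p'$. It remains to show that $\rho(x)\to\rho(p_0)$ as $x\uparrow p_0$. This is clear if $\mathbb EJ=0$.

Otherwise let $\varphi_x(y)$ be the right side of (1), with $x$ in place of $p_0$, and let $y(x)$ be its smallest fixed point. As $x\uparrow p_0$, $y(x)$ decreases to a fixed point $y^*$ of $\varphi_{p_0}$. Suppose that $y^*>y(p_0)$. Having two fixed points, the power series $\varphi_{p_0}$ is strictly convex or is the identity.

If it is strictly convex, then $\varphi_x(y)<y$ for some $y<y^*$ and all $x$ near $p_0$. This contradicts $y(x)\ge y^*$.

If it is the identity, then $p_0=1$, and $J\ge1$ implies $D=J=2$. In particular, $M=\Omega(n)$. Call a degree-2 vertex *inner* if both its neighbours have degree 2, and *boundary* if exactly one does. By Proposition 5, with probability $1-o(1)$ there are $\Omega(n)$ inner vertices and $o(n)$ boundary vertices.

In such a graph, choose adjacent inner vertices $u,v$, and an oriented edge $ab$ with $d_a\ne2$ and $b\notin\Gamma(v)\cup\{v\}$. There are $\Omega(n^2)$ choices. Replace $uv,ab$ by $ua,vb$. The result has $o(n)$ boundary vertices, one of which is $u$. So it arises in at most $o(n)\cdot2m=o(n^2)$ ways. This contradicts the fact that we started from almost all graphs, and completes the proof of Proposition 6. ∎

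## 4. Joining the large components

Fix $\varepsilon,\eta>0$. Couple $R=G_{p'}\subseteq G_p$, and call the edges of $R$ *red*. Given $G$ and $R$, the other edges are open independently with probability at least $\eta p$.

Let $Z$ be the set of vertices in red components of order less than $k$, where $k\ge2$. A *split* is a partition of $[n]\setminus Z$ into unions $X,Y$ of red components, with $|X|,|Y|\ge\varepsilon n$. There are at most $2^{n/k}$ splits. If every split has an open path between its sides, then
$$L_1(G_p)\ge N_{\ge k}(R)-2\varepsilon n.\tag{11}$$

In Sections 4.1 and 4.2 we prove that (11) holds wvhp for large fixed $k$. In each case we first discard an exponentially unlikely event. We then bound the failure probability for one split by $e^{-\gamma n}$, with $\gamma>0$ independent of $k$.

### 4.1 The case $p\to0$

Let $\beta=\varepsilon/5$, and call a vertex *active* if its degree is at least $\beta/p$. Wvhp at most $2\beta n$ red edges meet inactive vertices. Each side of every split then contains at least $\beta n$ active vertices.

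**Claim.** *Put $\delta=\beta^2/64$. Wvhp, all disjoint sets $X,Y$ of at least $\beta n$ active vertices satisfy*
$$\sum_zs_z\ge\delta n/p,\qquad\text{where }s_z=\min\bigl(|\Gamma(z)\cap X|,|\Gamma(z)\cap Y|\bigr).$$

*Proof.* Fix $X,Y$ and $A\subseteq[n]$. Call a pair *special* if it joins $X$ to $A^c$, or $Y$ to $A$. Let $P_t$ be the probability of exactly $t$ special edges, and suppose that $t+2\le2\delta n/p$.

There are at least $\beta n/2$ choices each for $u\in X$ and $v\in Y$ meeting at most $\beta/(4p)$ special edges. Given these, there are at least $\beta/(4p)$ choices each for non-special edges $ua$ and $vb$ with $a\notin\Gamma(v)\cup\{v\}$ and $b\notin\Gamma(u)\cup\{u\}$.

Necessarily $a\in A$ and $b\notin A$. So replacing $ua,vb$ by $ub,va$ adds two special edges. There are at most $4(t+2)^2$ reverse moves, which gives $P_t\le P_{t+2}/4$.

Thus at most $\delta n/p$ special edges occur with probability $e^{-\Omega(n/p)}$. Take a union bound over the at most $6^n$ triples $(X,Y,A)$. Then choose $A=\{z:|\Gamma(z)\cap Y|\le|\Gamma(z)\cap X|\}$. ∎

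Apply the claim to the active parts $X,Y$ of a split. If at least $\delta n/(4p)$ edges join them, all are closed with probability at most $e^{-\eta\delta n/4}$.

Otherwise, the vertices $z\notin X\cup Y$ with $s_z\ge\delta/(4p)$ contribute at least $\delta n/(4p)$ to the sum. Independently, each fails to have open edges to both sets with probability at most
$$1-(1-e^{-\eta ps_z})^2\le e^{-cps_z},\qquad c=c(\eta,\delta)>0.$$
The product is at most $e^{-c\delta n/4}$, as required.

### 4.2 The case $p=\Omega(1)$ and $n_+=\Omega(n)$, in regime I or III

Let $G'=G\setminus R$, with degrees $d'$. Given $R$, the graph $G'$ is uniform among graphs with degrees $d'$ that share no edge with $R$. Let $V_X$ be the set of ends of those $G'$-edges that meet $X$.

There are constants $c>0$ and $K$, independent of $k$, such that the following hold wvhp for every large fixed $k$.

**(a)** *At least $cn$ vertices have $d'_v\ge2$.*

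Fix two edges at each vertex of degree at least 2. Both are non-red with probability at least $\eta^2$. Apply Azuma's inequality.

**(b)** *Each side $X$ of every split has $|V_X|\ge cn$.*

Choose one root in each red component of $X$. Then $X$ is the set reachable from the roots in $G-(V_X\setminus X)$. If $|V_X|<cn$, the roots and the sets $V_X$ and $V_X\cap X$ can be chosen in at most $\exp\bigl(n(h(1/k)+h(c)+c)\bigr)$ ways. All edges meeting $X\setminus V_X$ must be red. For $c\le\varepsilon/2$, this has probability at most $(1-\eta)^{\varepsilon n/4}$. Take $c$ small and $k$ large.

**(c)** *The vertices of $Z$ with $d_z>K$, called heavy, have volume at most $cn/10$.*

In regime I, (10) shows that $Z$ wvhp meets fewer red edges than any fixed positive multiple of $n$. Apply (F2) to $R$. In regime III, choose $K$ with $\mathbb E[D;D>K]<c/20$. This handles the degrees in $(K,K']$ for any fixed $K'$. Estimate (9) handles the degrees above a suitable $K'=K'(k)$.

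Now condition on an $R$ satisfying (a) and (c), and fix a split. A vertex *touches* $X$ if it lies in $X$ or has a $G'$-neighbour there. It is *mixed* if it touches both $X$ and $Y$. Let $\Omega_t$ be the event that there are exactly $t$ mixed vertices and $|V_X|,|V_Y|\ge cn-7t$. We show that $\Omega_t$ is unlikely for small $t$. Below, $\delta$ is small in terms of $c$ and $K$ only.

**Receivers and donors.** Suppose that there are at most $3\delta n$ mixed vertices and that $|V_X|,|V_Y|\ge cn/2$.

Call a vertex *spoiled* if it is mixed, heavy, or a $G'$-neighbour of a mixed or heavy vertex of $Z$. At most $cn/5+3(K+1)\delta n\le cn/4$ vertices are spoiled. A *receiver* is an unspoiled vertex with $d'_u\ge2$. By (a), there are at least $cn/2$ receivers.

An *$X$-donor* is an unmixed vertex with $d'_v\ge1$ that sends at least a proportion $1/K$ of its $G'$-edges to $X$. Consider an unspoiled $v\in V_X$; it is not in $Y$. If $v\in Z$, it is a donor. If $v\in X$, then either all its $G'$-edges go to $X$, or it has a neighbour in $Z$ that is a donor of degree at most $K$. So there are at least $cn/(4(K+1))$ $X$-donors. The same holds for $Y$.

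**Swaps.** A *random swap at $u$* chooses a uniform vertex $v$, and uniform $G'$-neighbours $a$ of $u$ and $x$ of $v$. It replaces $ua,vx$ by $ux,va$ if the four vertices are distinct and neither new pair lies in $R\cup G'$. Otherwise it does nothing. For each $u$, this is a symmetric Markov kernel.

Suppose that $u$ is a receiver not touching $X$, that $v$ is an $X$-donor, and that $x\in X$. Then $ux$ is a non-edge and $a\in Y\cup Z$. If $a\in Y$, the swap is valid because $v$ does not touch $Y$. If $a\in Z$, then $d_a\le K$, and the swap is valid for all but $K+1$ donors.

After the swap, $u$ touches $X$. No mixed vertex ceases to be mixed:

- $u$ and $v$ were unmixed, and so was $a$ if $a\in Z$;
- if $a\in Y$, it loses a neighbour outside $X$;
- $x\in X$ loses a neighbour outside $Y$.

If $u$ already touched $Y$, it still does for at least half the choices of $a$, since $d'_u\ge2$. If $u$ touched neither side, make a second swap using a $Y$-donor and another original edge at $u$. The same checks show that this swap is valid for all but $K+1$ donors, and keeps every originally mixed vertex mixed. The roles of $X$ and $Y$ are symmetric.

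**The estimate.** Choose $u$ uniformly, and perform one or two random swaps at $u$, with probability $1/2$ each. Start in $\Omega_t$ with $t\le2\delta n$. By the above, with probability at least $c'=c'(c,K)>0$, the vertex $u$ becomes mixed and all originally mixed vertices stay mixed. At most seven neighbourhoods change, so the result then lies in $\Omega_{t+j}$ for some $1\le j\le7$.

If instead we start from the uniform law, symmetry shows that the resulting graph is uniform and independent of $u$. Hence, for small $\delta$,
$$\mathbb P(\Omega_t)\le\frac{t+7}{c'n}\sum_{j=1}^7\mathbb P(\Omega_{t+j})\le\frac12\max_{1\le j\le7}\mathbb P(\Omega_{t+j}).$$
Iterating gives $\mathbb P(\Omega_t)\le2^{-\delta n/7}$ for $t\le\delta n$. So the probability that $|V_X|,|V_Y|\ge cn$ while at most $\delta n$ vertices are mixed is at most $n2^{-\delta n/7}$.

Each mixed vertex gives an $X$–$Y$ path of length at most two in $G'$, all of whose edges meet that vertex. From $\delta n$ such paths we can select $\delta n/3$ edge-disjoint ones. Each is open with probability at least $(\eta p)^2$. This gives the required bound, with an exponent independent of $k$.

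### 4.3 The case $p=\Omega(1)$ and $n_+=o(n)$

Here we show that $(N_{\ge3}(G_p)-L_1(G_p))/n\to0$ in probability. By (2), we may assume that $p\to1$ or $n_+\to\infty$.

Let $Q$ be the set of non-leaves of $G$. For $a\in Q$, let $\ell_a$ be the number of leaves adjacent to $a$ in $G$. Write $a\nleftrightarrow b$ if no open path joins $a$ and $b$. It suffices to prove that
$$\mathbb E\sum_{a,b\in Q:\ a\nleftrightarrow b}\ell_a\ell_b=o(n^2).\tag{12}$$
Indeed, one component then carries all but $o(n)$ of the $\ell$-weight, and every component of order at least 3 meets $Q$. Only edges within $Q$ affect the relation $\nleftrightarrow$ on $Q$, so we percolate only those.

**Non-adjacent pairs.** Choose leaves $u$ at $a$ and $v$ at $b$. Replace $ua,vb$ by $uv$ and an open edge $ab$. This multiplies the probability by $p$, and makes $ab$ a bridge of the open graph on $Q$. The oriented bridge and $u$ determine the reverse move. So these pairs contribute at most $2nn_+/p=o(n^2)$.

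If $p\to1$, adjacent pairs contribute at most $(1-p)n^2$, and we are done. So assume that $n_+\to\infty$. Fix $\beta>0$. Call $a\in Q$ *small* if $\ell_a\le\beta n$, and *big* otherwise.

**Two small vertices.** If $ab\in G$ and $a\nleftrightarrow b$, opening $ab$ makes it a bridge. Bridges form a forest, and on any forest of small vertices $\sum_{ab}\ell_a\ell_b\le\beta n^2$. So the part $\Sigma$ of the sum in (12) coming from all small pairs satisfies $\mathbb E\Sigma\le2\beta n^2/p+o(n^2)$.

**A small vertex adjacent to a big one.** Given $G$ and a big vertex $b$, let $W_b$ be the total weight of the small neighbours of $b$. Vertices $b$ with $W_b\le\sqrt\beta\,n$ contribute $O(\sqrt\beta\,n^2)$.

For any other $b$, Chebyshev's inequality shows that its open small neighbours have weight at least $p\sqrt\beta\,n/2$, except with probability $4\sqrt\beta/p$. When they do, the small vertices not connected to $b$ have weight at most $2\Sigma/(p\sqrt\beta\,n)$. The total contribution is therefore $O(\sqrt\beta\,n^2)+o(n^2)$.

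**Two big vertices.** Suppose that big vertices $a,b$ have exactly $t$ common neighbours. Choose $z\in Q\setminus\{a,b\}$ that is not a common neighbour, and leaves $u$ at $a$ and $v$ at $b$.

If $za\notin G$, take a neighbour $z'\notin\{a,b\}$ of $z$, and replace $zz',ua$ by $za,uz'$. Do the same for $b$ if necessary. This is possible because $d_z\ge2$.

There are at least $(n_+-t-2)\beta^2n^2$ such moves. The result has $t+1$ common neighbours of $a,b$, and arises in at most $3(t+1)n^2$ ways. It also has $\ell_a,\ell_b\ge\beta n/2$, and any graph has at most $4/\beta^2$ such pairs. So, for fixed $t$, the expected number of big pairs with $t$ common neighbours tends to zero.

A pair with at least $t$ common neighbours is disconnected with probability at most $(1-p^2)^t$. Hence big pairs contribute $o(n^2)$. Letting $\beta\to0$ proves (12).

### 4.4 Proof of Theorem 1 in regimes I–III

We always have $L_1+L_2\le N_{\ge k_0}+2k_0$. So Proposition 6 gives $L_1+L_2\le(\rho+2\varepsilon)n$ wvhp.

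On a subsequence, one of Sections 4.1–4.3 applies. In the first two cases, (11) and Proposition 6 give $L_1\ge(\rho-3\varepsilon)n$ wvhp. In the third, the same bound holds with probability $1-o(1)$. Since $\varepsilon$ is arbitrary, the theorem follows in these regimes. ∎

## 5. Regime IV

For a sequence $d'$ of nonnegative integers with even sum, put $M'=\sum_{d'_i\ne2}d'_i$. For $j\ne2$, put $\pi_j=j|\{i:d'_i=j\}|/M'$. For $0\le x<1$, define
$$\psi(x)=\frac{\sum_{i:\,d_i'>0}d'_i(x^{d'_i-1}-x)}{(1-x)M'}=\pi_1-\sum_{j\ge3}\pi_j(x+\dots+x^{j-2}).\tag{13}$$
Let $\xi'$ be its smallest zero, or 1 if there is none. Any pointwise limit of functions of this form is strictly decreasing or identically 1. So pointwise convergence implies convergence of the zeros.

**Lemma 7.** *Fix $\varepsilon>0$ and suppose that $M'\to\infty$. With probability $1-e^{-\Omega(M')}$, the configuration multigraph with degrees $d'$ has a component containing a proportion $1-\xi'^2\pm\varepsilon$ of its edges, and every other component contains a proportion at most $\varepsilon$.*

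*Proof.* First suppose that no degree is 0 or 2. Pass to a subsequence on which each $\pi_j$ converges, and assign the missing mass to $j=\infty$. Then $\xi'$ tends to the extinction probability $\xi_\infty$ of the process that has $j-1$ children with the limiting probability $\pi_j$. If $\pi_1\to1$, almost all edges are isolated and the claim is clear.

Otherwise, split each vertex of degree above $2K$ into vertices with degrees in $[K,2K]$. On a further subsequence, [BR, Theorems 2 and 25] apply to this bounded-degree model. They give the following, with exponential error bounds.

- Its giant has edge proportion close to $1-\xi_K^2$, where $\xi_K$ is the corresponding extinction probability. We have $\xi_K\to\xi_\infty$, because splitting changes $\psi(x)$ by $O_x(x^K)$.
- For $K>2s$, its components with at most $s$ edges contain no split vertex. Their limiting edge proportion is independent of $K$, and tends to $\xi_\infty^2$ as $s\to\infty$.

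Undoing the splitting preserves these small components and can only enlarge the giant. This proves the claim when there are no degree-2 vertices.

Now insert the degree-2 vertices one at a time. When there are $e$ edges, the new vertex forms a loop with probability $1/(2e+1)$, and otherwise subdivides a uniform edge. This generates the configuration model. If a fixed union of original components currently has $X$ edges, then $X/(e+\frac12)$ is a martingale with increments at most $1/e$. The squared increments sum to $O(1/M')$. Apply Azuma's inequality to each original component and to their union. ∎

Put $s=M+(1-p)n$, so that $s\to\infty$ and $s=o(n)$. In the configuration model for $d$, the $M$ half-edges at vertices of degree other than 2 are paired to distinct degree-2 vertices with probability $(1-o(1))^M$. The rest has degrees at most 2, and is then simple with probability bounded below [B]. So the whole multigraph is simple with probability $e^{-o(s)}$.

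Given its degrees, a percolated configuration model is again a configuration model [BR, Lemma 16]. Let $d'$ be the degree sequence of $G_p$. It follows that, for any fixed $c>0$, the probability that $M'\ge cs$ while the conclusion of Lemma 7 fails for $G_p$ is $o(1)$.

Given $G$, the variable $M'$ has mean $\Theta(s)$, and $M'\psi(x)$ has mean
$$\frac p{1-x}\sum_id_i\bigl((1-p+px)^{d_i-1}-x\bigr).$$
One edge changes either variable by $O_x(1)$. By the Efron–Stein inequality, both variances are $O_x((1-p)m)=O_x(s)$.

The ratio of the two means has the form of the right side of (13), and its zero, in the sense above, is $\xi$. Hence $M'=\Theta(s)$ with probability $1-o(1)$, and $\xi'-\xi\to0$ in probability.

Finally, $G_p$ has $n+o(n)$ edges. In each component, the numbers of vertices and edges differ by at most $M'+1=o(n)$. This completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 2

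Let $x$ have fixed sum $r$ and entries at most $r/N$, where $N\le n$ is an integer tending to infinity. Order a sample from $\mu_x$ at random. Its relative entropy with respect to $r$ independent samples from $x/r$ is
$$\log(r^r/r!)-S(x)-\sum_jx_j\log x_j.$$
By Lemma 4(b), this is convex in $x$. So it is largest when $x$ is uniform on $N$ coordinates, where it is $o(1)$. Thus $\mu_x$ is within $o(1)$ of independent sampling in total variation. Also, $\sum h(x_j)-S(x)$ equals a constant depending only on $r$, plus $o(1)$.

For invariant $q$, a row whose degree class has at least $\sqrt{n\Delta}$ members has all entries $o(1)$. Apply the previous paragraph to such rows of degree at most $T$, and Lemma 4(a) to the other rows. Letting $T\to\infty$ slowly shows that $B-H$ is constant up to $o(n)$ on invariant matrices. Hence $H(w)-H(q^*)=o(n)$.

By first-order optimality, $H(w)-H(q^*)$ is the sum of the Bernoulli relative entropies of $q^*_{ij}$ with respect to $w_{ij}$. This sum is at least $\sum_{i<j}(\sqrt{q^*_{ij}}-\sqrt{w_{ij}})^2$. Cauchy–Schwarz now gives $\sum|q^*_{ij}-w_{ij}|=o(n)$.

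Optimality along a four-cycle gives, for distinct $i,i',j,j'$,
$$w_{ij}w_{i'j'}(1-w_{ij'})(1-w_{i'j})=w_{ij'}w_{i'j}(1-w_{ij})(1-w_{i'j'}).$$
So any two rows of $w$ with bounded sums and entries $o(1)$ are proportional, up to $o(1)$ in $\ell^1$.

It follows that, given $D$, the variable $J$ is $\mathrm{Bin}(D,\alpha)$. Substituting $\xi=\alpha y+(1-\alpha)(1-p_0)$ in (1) gives the stated formula. ∎
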